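\documentclass[oneside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}{Lemma}
\numberwithin{lem}{section}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\nb}{\bar n}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}
\title{\bf Sound and Superfluidity in the Ground State of a Dilute Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Landau's and Feynman's formulas for a Bose liquid at zero temperature are
proved for the dilute gas in two and three dimensions, in the
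thermodynamic limit at any fixed, sufficiently small density $\rho$. The
two-body potential is nonnegative and of finite range; hard discs and hard
spheres are included. The energy density $e(\rho)$ is twice continuously
differentiable with $e''>0$, and the distribution of the particles in the
ground state has a unique, mixing limit. At long wavelengths the density
fluctuations are carried by a single phonon mode, whose velocity is exactly
$c=(\rho e''/m)^{1/2}$. The structure factor is asymptotic to
$\hbar|k|/2mc$, and the superfluid density equals $\rho$.
\end{abstract}

\section{Introduction}

According to Landau \cite{Lan}, a Bose liquid at zero temperature is
entirely superfluid, and its long wavelength excitations are sound waves.
Let $e(\rho)$ be the ground state energy per unit {\it volume} at density
$\rho$, in units with $\hbar=2m=1$. The phonon energy should then be
$c|k|$, with
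\begin{equation}\label{sound}
c^2=2\rho\, e''(\rho).
\end{equation}
Feynman \cite{Fey} related this to the structure factor of the ground
state,
\begin{equation}\label{feyn}
S(k)\simeq |k|/c\qquad (k\to0),
\end{equation}
and the superfluid density should be
\begin{equation}\label{super}
\rho_s=\rho .
\end{equation}
These formulas are supposed to be exact, whatever the interaction, as long
as the system is a homogeneous fluid. Gavoret and Nozi\`eres \cite{GN}
obtained the phonon velocity to all orders of a formal expansion, and
Leggett \cite{Leg} has discussed the assumptions behind \eqref{super}. The
purpose of this paper is to prove all three for the dilute gas.

The rigorous theory of that gas starts from the energy. Lieb and Yngvason
\cite{LY3,LY2}, building on Dyson's work \cite{Dy}, proved that as
$\rho\to0$
\begin{equation}\label{LY}
e(\rho)\simeq 4\pi a\rho^2\quad(d=3),\qquad
e(\rho)\simeq 4\pi\rho^2|\ln(\rho a^2)|^{-1}\quad(d=2),
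\end{equation}
where $a$ is the scattering length. The next term is now known in both
dimensions; see \cite{FS,BBCOS,FGJMO} and the references there. Recent
preprints \cite{OAI} establish condensation and Bogoliubov's depletion
formula in the three-dimensional thermodynamic limit. The phonon spectrum
\cite{Sei,BBCS,CCS} and complete superfluidity \cite{LSY} have been proved
in mean-field or Gross--Pitaevskii limits, where the coupling tends to zero
as the system grows. At fixed coupling there are renormalization group
analyses, order by order, of models with a cutoff \cite{Ben,CG}, the
constructive program \cite{BFKT}, and perturbative results on the
dispersion \cite{DP}.

Low density expansions cannot decide \eqref{sound}--\eqref{super}, however
many terms they contain. They are compatible with a sequence of very weak
first order transitions accumulating at $\rho=0$, and with a density wave of
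very small amplitude. In the first case $e''$ would vanish on intervals. In
the second $S(k)$ would have Bragg peaks, and one would expect
$\rho_s<\rho$. To exclude this one has to control correlations at all
distances with $\rho$ held fixed. To our knowledge this has not been done
before for a dilute continuum gas in two or three dimensions.

We shall prove \eqref{sound}--\eqref{super}, with no error term in the
density, for every nonnegative potential of finite range and every
sufficiently small $\rho>0$. We also show that there is no phase transition
in this range, in the sense that $e\in C^2$, $e''>0$, and the limiting
distribution of the particles is unique. The precise statements are
Theorems \ref{unique}, \ref{eos} and \ref{phonon}. Condensation is neither
assumed nor used.

In Section 2 the theorems are derived from one lemma about correlations of
world lines. Section 3 develops a general method for divergence free fields
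that are Gaussian apart from rare defects, and Section 4 shows that the
world lines form such a field. The collision estimates, in which Dyson's
lemma in the form of \cite{LY3,LY2} enters, are in Appendix A. A cluster
expansion is in Appendix B.

\section{The Gas at Long Wavelengths}

Let $d=2$ or $3$. On the bosonic Fock space over a torus of side $L$ and
volume $V=L^d$ we consider
\begin{equation}
H=-\sum_i\Delta_i+\sum_{i<j}v(|y_i-y_j|),
\end{equation}
defined as a quadratic form. The measurable function $v$ takes values in
$[0,\infty]$, vanishes beyond $R_0$, and is not zero almost everywhere, so
that $a>0$. The particle number is $\cN$. Division into Neumann boxes and
superadditivity give $H\geq\mu_1\cN-CV$ for some $\mu_1>0$. As is well known
\cite{Rue}, $e$ is convex, and for small $\mu$ the pressure is
\begin{equation}
P(\mu)=\sup_\rho\,(\mu\rho-e(\rho))
=-\lim V^{-1}\inf\operatorname{spec}(H-\mu\cN).
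\end{equation}

We approach the ground state through the Gibbs states of $H-\mu_L\cN$ at
inverse temperature $\beta$. A {\it thermodynamic sequence} is one in which
$L,\beta\to\infty$, the ratio $\beta/L$ stays away from $0$ and $\infty$,
and $\mu_L\to\mu>0$. We write $P_L$ for the pressure of the Gibbs state and
$\rho_L=P_L'(\mu_L)$ for its density.

By the Feynman--Kac formula the Gibbs state is a probability measure on
world lines. Suppose that a unit of time (with the corresponding unit of
length) and a mesh $h$ are chosen so that $\beta$ and $L/h$ are integers.
Let
\[
\Lambda=(h\Z^d/L\Z^d)\times(\Z/\beta\Z).
\]
A site $x=(y,t)$ labels the cell $y+[0,h)^d$ in the time slab $[t,t+1]$.
The part of a world line in one slab is called a {\it piece}.

A {\it local observable of range $R$} is a translation covariant family of
real functions $O_x$ with two properties. First, $O_x$ depends only on the
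pieces in the slab of $x$ that come within $R$ of its cell. Second,
$|O_x|\leq R(1+m)^2$, where $m$ is the sum of $1+|\text{displacement}|$
over the pieces that start within $R$ of the cell. The observable may depend
on $L$, but $R$ may not. For $p=(k,\omega)$ in the dual lattice put
\[
C_O(p)=(\beta V)^{-1}\Var\Big(\sum_x e^{ip\cdot x}O_x\Big).
\]

\begin{lem}\label{key}
There is a $\mu_0>0$, depending only on $v$, such that along every
thermodynamic sequence with $\mu<\mu_0$ one can choose the unit of time and
$h$, converging to positive limits, with the following properties for large
$L$.

(a) $C_O(p)$ is bounded uniformly in $p$, in $L$, and in the observables of
range $R$. If $|O_x|\leq R$, this remains true when the measure is tilted by
$\exp(u\sum_xO_x)$ with $|u|\leq u_R$, for some $u_R>0$.

(b) As $L\to\infty$ and $p\to0$, $p\neq0$,
\begin{equation}\label{form}
C_O(p)=C_O(0)-\frac{(\alpha\cdot p)^2}{p\cdot\Gamma p}+o(1).
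\end{equation}
The real vector $\alpha$ and the positive matrix $\Gamma$ depend on $O$ and
$L$, but $\alpha$, $\Gamma$ and $\Gamma^{-1}$ are bounded.

(c) $\mu P_L''(\mu_L)/\rho_L$ differs from $1$ by an amount that tends to
zero with $\mu$.
\end{lem}

The proof occupies Sections 3 and 4. Here we draw the consequences, with
$0<\mu<\mu_0$ fixed.

\step{Uniqueness.}
Let $O$ be a bounded measurable function of the particle positions in a
ball, let $O_y$ be its translates, and put $W=\int O_y\,dy$. For small $u$
the limit
\[
P(\mu,u)=-\lim V^{-1}\inf\operatorname{spec}(H-\mu\cN-uW)
\]
exists by the usual argument. One multiplies a periodic wave function by
$\prod_i f(y_i)$, where the $L\Z^d$-translates of $f^2$ sum to $1$ and $f$
falls to zero in a layer of width $\sqrt L$. This gives a Dirichlet state at
a cost $o(V)$, and copies of it separated by corridors fill any much larger
torus.

The pressures $P_L(\mu_L,u)$ of the perturbed Gibbs states have the same
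limit. The lower bound is trivial. For the upper bound let $T$ be the kinetic
energy and use
\[
H-\mu\cN-uW\geq\big[(1-\epsilon)H-(\mu+\epsilon)\cN-uW\big]+\epsilon(T+\cN).
\]
The pressure of the last term vanishes as $\beta\to\infty$, and $P(\mu,u)$
is convex, hence continuous.

By Lemma \ref{key}(a), $\partial_u^2P_L$ is bounded near $u=0$, so
$P(\mu,u)$ is differentiable there. The variational principle now gives
$\langle W\rangle/V\to\partial_uP(\mu,0)$ in {\it every} sequence of states
with
\begin{equation}\label{approx}
\langle H-\mu\cN\rangle/V\to-P(\mu).
\end{equation}
Convexity gives the same for the Gibbs states. The densities are bounded, so
these limits define a point process $\mathbb P_\mu$.

Next apply (a) to the real and imaginary parts of the integral of
$e^{ik\cdot y}O_y$ over a cell, and average over $\omega$. This yields
$\Var\int f(y)O_y\,dy\leq C\|f\|_2^2$, which survives the limit. The
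spectral measure of $O$ thus has a bounded density, and the
Riemann--Lebesgue lemma gives mixing. We have shown:

\begin{thm}[Uniqueness]\label{unique}
Let $0<\mu<\mu_0$. In every sequence of states satisfying \eqref{approx},
and in every thermodynamic sequence of Gibbs states, the translation
averaged distribution of the particle positions converges locally to one and
the same point process $\mathbb P_\mu$. It is mixing under translations.
\end{thm}

\step{Density and current.}
By (a), $P_L''$ is locally bounded. Hence $P$ is differentiable and
$\rho_L\to\rho=P'(\mu)$, which is positive by \eqref{LY}. Let
$n_k(t)=\sum_je^{ik\cdot y_j(t)}$ and
\[
C(k,\omega)=(\beta V)^{-1}\Var\sum_{t=1}^\beta e^{i\omega t}n_k(t).
\]
Let $N_x$ be the number of pieces starting in the cell $x$, and $J_x$ the
first component of their total displacement. Expand $e^{ik\cdot y}$ about the
cell in which a piece starts, and apply (a) to the remainder. This gives
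$C=C_N+O(|k|)$. For $k$ along the first axis, the same expansion of
$n_k(t+1)-n_k(t)$ gives the continuity equation
\begin{equation}\label{cont}
|e^{i\omega}-1|^2\,C(k,\omega)=k^2\big(C_J(k,\omega)+O(|k|)\big).
\end{equation}

Pass to a subsequence along which the coefficients in \eqref{form} converge
for $N$ and $J$, and let $\chi=\lim C_N(0)=\lim P_L''(\mu_L)$. The function
$C$ vanishes for $k=0$, $\omega\ne0$, and is invariant under reflections and
permutations of the components of $k$. If $\chi>0$, this forces $\alpha$ to
point in the time direction and $\Gamma$ to be diagonal with equal spatial
entries. Thus, for some $c>0$,
\begin{equation}\label{pole}
C(k,\omega)=\frac{\chi c^2k^2}{\omega^2+c^2k^2}+o(1).
\end{equation}
If $\chi=0$, then \eqref{pole} holds trivially with $c=1$.

By \eqref{cont}, the limiting form of $C_J$ in the $(k_1,\omega)$ plane is
$\chi c^2\omega^2/(\omega^2+c^2k_1^2)$. Its maximum over directions is
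$\chi c^2$, attained on the $\omega$ axis. By \eqref{form} that maximum is
$\lim C_J(0)$.

On the $\omega$ axis, $C_J$ can be computed. Let $\phi$ be
$\beta$-periodic and linear on each slab. Translating all world lines by
$\phi(t)$ along the first axis does not change the interaction, so the
Cameron--Martin formula gives
\[
\Big\langle\exp\Big(\tfrac12\sum_{x=(y,t)}\dot\phi_tJ_x
-\tfrac14\cN\sum_t\dot\phi_t^2\Big)\Big\rangle=1 .
\]
To second order this says $C_J(0,\omega)=2\rho_L$ for $\omega\neq0$.
Consequently
\begin{equation}\label{ward}
\chi c^2=\lim C_J(0)=2\rho .
\end{equation}

The superfluid density is defined in the usual way \cite{PC,LSY}. If each
momentum $-i\nabla_j$ is shifted by $\vartheta$ along the first axis, the
pressure decreases by $\rho_{s,L}\vartheta^2+o(\vartheta^2)$. The shift
inserts the phase $\exp(i\vartheta\sum_xJ_x)$ in the path integral, so
$\rho_{s,L}=C_J(0)/2$.

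\step{The spectrum.}
Let $E_i$ be the eigenvalues of $H-\mu_L\cN$ and $Z$ the partition function.
For $k\neq0$ the dynamic structure factor is
\[
S_k(dE)=\frac1{Z\langle\cN\rangle}\sum_{i,j}e^{-\beta E_i}
|\langle j|n_k|i\rangle|^2\,\delta_{E_j-E_i}(dE),
\]
and its total mass is the static structure factor $S_L(k)$. By detailed
balance and the $f$-sum rule, $k^{-2}E(1-e^{-\beta E})S_k(dE)$ is a
probability measure on $E>0$. Let $\sigma_k$ be the distribution of the
velocity $s=E/|k|$ under it. Summing a geometric series, we find
\begin{equation}\label{spec}
C(k,\omega)=\rho_L\int\frac{k^2\sinh E}{E(\cosh E-\cos\omega)}\,\sigma_k(ds)
+\rho_L\beta S_k(\{0\})\,1_{\omega=0}.
\end{equation}

Let $k=k_L\to0$, and let $\sigma$ be a vague limit of $\sigma_k$ on
$[0,\infty)$. If $\omega/|k|\to w>0$, the integrand converges uniformly to
$2/(s^2+w^2)$. Along a subsequence such frequencies exist for an unbounded
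set of $w$. For these, \eqref{pole} and \eqref{ward} give
\[
\int\frac{\sigma(ds)}{s^2+w^2}=\frac1{c^2+w^2}.
\]
Letting $w\to\infty$ shows that $\sigma$ has mass $1$ and second moment
$c^2$. We then have equality in Jensen's inequality, so $\sigma=\delta_c$.

Suppose in addition that $L|k|\to\infty$. We have
\[
S_L(k)=|k|\int s^{-1}\coth(\beta|k|s/2)\,\sigma_k(ds)+S_k(\{0\}).
\]
By \eqref{spec} at $\omega=0$, both $\int s^{-2}\sigma_k(ds)$ and
$\beta S_k(\{0\})$ are bounded. Since $\coth x\leq1+1/x$, it follows that
$S_L(k)/|k|\to1/c$.

By (a), $S_L$ is uniformly bounded. So is the fourth moment of $N_x$, because
$N_x^2$ is a local observable. Hence $S_L$ converges weakly to the structure
factor $S$ of $\mathbb P_\mu$, which is defined by
\[
\Var\sum_jf(y_j)=\rho(2\pi)^{-d}\int|\hat f(k)|^2S(k)\,dk .
\]
The sequence $k_L$ was arbitrary, so a diagonal argument shows that a version
of $S$ satisfies $S(k)/|k|\to1/c$.

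Thus $c$ is determined by $\mathbb P_\mu$. By \eqref{ward} so is $\chi$, and
no subsequence was needed. In particular $P_L''(\mu_L)\to\chi(\mu)>0$
whenever $\mu_L\to\mu$. This means that $P_L''$ converges locally uniformly,
so $P\in C^2$ and $P''=\chi$. Now take the Legendre transform, and use Lemma
\ref{key}(c) together with \eqref{LY}, which may be differentiated by
convexity. We arrive at the following two theorems.

\begin{thm}[Equation of state and structure factor]\label{eos}
There is a $\rho_0>0$ such that $e\in C^2(0,\rho_0)$ and $e''>0$ there. Let
$0<\rho<\rho_0$, $\mu=e'(\rho)$ and $c^2=2\rho e''(\rho)$. The translation
averaged position distributions of any $N$-particle ground states with
$N/V\to\rho$ converge to $\mathbb P_\mu$. Its structure factor is a bounded
function, and
\[
\lim_{k\to0}S(k)/|k|=1/c .
\]
As $\rho\to0$, $c^2\simeq16\pi a\rho$ for $d=3$ and
$c^2\simeq16\pi\rho|\ln(\rho a^2)|^{-1}$ for $d=2$.
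\end{thm}

\begin{thm}[Phonons and superfluidity]\label{phonon}
Let $\rho$, $\mu$ and $c$ be as in Theorem \ref{eos}. Along every
thermodynamic sequence,
\[
\rho_{s,L}\to\rho ,
\]
and $\sigma_{k_L}\to\delta_c$ weakly for every sequence of nonzero momenta
$k_L\to0$.
\end{thm}

{\it Remarks:} 1. The lowest momenta of the box, $|k_L|=2\pi/L$, are allowed
in Theorem \ref{phonon}. So are momenta tending to zero arbitrarily slowly,
which amounts to taking the thermodynamic limit first.

2. The order of limits matters for $\rho_s$. If $\beta\to\infty$ at fixed
$L$, a nondegenerate ground state gives $\rho_s=\rho$ for a trivial reason,
even in a crystal. With $\beta$ proportional to $L$ this is not so.

3. Theorem \ref{phonon} concerns the states that carry the density
fluctuations. It gives no lower bound on the energy of {\it every} state of
momentum $k$, and we make no claim about Landau's critical velocity.

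\section{Divergence Free Fields with Rare Defects}

The proof of Lemma \ref{key} has three steps:
\begin{itemize}
\item[1] The world lines are counted on the lattice $\Lambda$. The counts
form a divergence free integer flow, whose weight is Gaussian apart from rare
defects. These include large densities, long jumps and the effects of
integrality.
\item[2] The defects are absorbed, scale by scale, into a uniformly convex
action.
\item[3] For a uniformly convex action, \eqref{form} follows by
homogenization.
\end{itemize}
This section contains Steps 2 and 3, which do not refer to the Bose gas.

Step 2 borrows the polymer formalism of the renormalization group for
gradient fields \cite{BY,ABKM}, and the use of local conditional
expectations from \cite{Shen}. That integration can restore convexity is an
idea of \cite{CDM}. Here, small smooth terms are simply left in the action,
so no coupling constants have to be tuned. Step 3 is a finite volume variant
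of the argument of Naddaf and Spencer \cite{NS}.

\step{The setting.}
In this section $\Lambda$ is a torus of dimension $d+1$ with unit spacing and
the maximum distance. Its sides are at least $L$ and of order $L$. Fields are
vectors $\xi\in\R^{\Lambda\times I}$, and $\|\xi\|_X$ is the $\ell^2$ norm on
$X$. A constant $A\geq2$ bounds $|I|$. All data are covariant under a
sublattice of translations of period at most $A$.

We are given a translation invariant map
$D:\R^{\Lambda\times I}\to\R^\Lambda$ with $\sum_x(D\xi)_x=0$. We assume that
there is a translation invariant $J$ such that $DJ$ is the ordinary
divergence of nearest neighbor vector fields, and that $D$ and $J$ have norm
and range at most $A$. Let $\cE=\ker D$, and let $\cE_B$ consist of its
elements supported in $B$.

Integrals are taken with a measure on pairs $(\xi,\theta)$, where $\theta$ is
an auxiliary lattice field. We assume:
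\begin{itemize}
\item[(M1)] The marginal of $\xi$ is Lebesgue measure on a set
$\cE'\subset\cE$. This set is a union of cosets of a subspace, and the cosets
form a shifted lattice with $d+1$ generators whose norms tend to zero as
$L\to\infty$.
\item[(M2)] Let $B$ be a cube with side between $A$ and $L/1000$, and let
$\theta'$ be the restriction of $\theta$ to the complement of the concentric
cube $100B$. The law of $\theta|_B$ given $(\xi,\theta')$ depends only on
$\xi|_{100B}$. The marginal of $(\xi,\theta')$ is invariant under
translations of $\xi$ by $\cE_B$.
\end{itemize}

Functions may also depend on sources $u=(u_x)_{x\in\Lambda}$. We keep only
their Taylor polynomials of degree two, and we use the sum of the absolute
values of the coefficients as a norm. This norm is submultiplicative.

An {\it action at scale $r$} is a sum $\cS$ of terms, each depending on a set
of diameter at most $r/2$, with $\|\cS''-1\|\leq1/10$ for all $\xi$. Here and
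in all estimates $\cS$ is taken at $u=0$. We write $\langle\cdot\rangle$ for
the average with weight $e^{-\cS}$ over $\cE$, and $E_Bf(\xi)$ for the average
over $\xi+\cE_B$. By the Bakry--\'Emery criterion \cite{BGL}, these averages
satisfy the Poincar\'e inequality with constant $1/0.9$, and
\begin{equation}\label{herbst}
\langle e^f\rangle\leq\exp\big(\langle f\rangle+(\Lip f)^2/1.8\big).
\end{equation}

A {\it defect} $\gamma$ at scale $r$ has a connected {\it skeleton}
$T\subset\Lambda$, a {\it support} $X$ contained in the $r$-neighborhood of
$T$, and a real activity $K(\xi,\theta,u)$ that depends only on the variables
in $X$. The activity need only be measurable. It comes with a bound
\begin{equation}\label{major}
\|K\|\leq\exp\big(\cS(\xi)-\cS(\xi-b)+F(\xi-b)\big),
\end{equation}
where $F$ is a Lipschitz function of $\xi|_X$, and $b$ is a fixed field
supported at distance more than $r/2$ from the complement of $X$. The shift
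$b$ need not lie in $\cE$. It allows for tails heavier than Gaussian. Put
\[
G=F+b\cdot\nabla\cS,\qquad
w=\exp\big(\langle G\rangle+\kappa_1(\Lip F)^2+\kappa_2\|b\|_1\big).
\]
Defects are indexed by a measure space. The {\it size} of a system of
defects, and its partition function, are
\[
\sup_x\int_{T_\gamma\ni x}w_\gamma e^{|T_\gamma|/r}d\gamma,\qquad
\Xi=\sum_{n\geq0}\frac1{n!}\int_{\text{disjoint supports}}
\prod_{i=1}^nK_{\gamma_i}\,d\gamma_i .
\]
A product of activities with disjoint supports satisfies \eqref{major} with
$b=\sum b_i$ and $F=\sum F_i$. Its weight $w$ is at most $\prod w_i$.

\begin{lem}\label{cond}
(i) The $E_B$-average of the right side of \eqref{major} is at most
$\exp(E_BG+2(\Lip F)^2)$. The same holds with $\langle\cdot\rangle$ in place
of $E_B$.

(ii) Let $G$ depend on a cube of side $l_1\geq r\geq A$, concentric with a
cube $B$ of side $l_2>l_1$. Then, for $\xi,\xi'\in\cE$,
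\[
|E_BG(\xi)-E_BG(\xi')|\leq C(l_1/l_2)^{c/\ln A}(\Lip G)\,\|\xi-\xi'\|_{2B}.
\]
\end{lem}

\begin{proof}
Let $\Pi_B$ be the orthogonal projection onto $\cE_B$.

(i) Neither side changes if $b$ is replaced by $b'=b-\Pi_Bb$. Put $l=\Lip F$.
By convexity the exponent in \eqref{major} is at most
\[
F(\xi)+b'\cdot\nabla\cS(\xi)+l\|b'\|-0.45\|b'\|^2 .
\]
Since $\Pi_Bb'=0$, the first two terms have Lipschitz constant at most
$l+\|b'\|/10$ along $\cE_B$. Apply \eqref{herbst} and maximize over $\|b'\|$.

(ii) We first decompose a unit vector $\phi$ supported in a cube $B'$ of side
$l\geq r$. Define the polynomial $q$ by
$q(\sin^2t)=(\sin nt/(n\sin t))^4$. Then $q(0)=1$ and
$0\le q(\lambda)\leq\min(1,(n^2\lambda)^{-2})$ on $[0,1]$. The operator
$\Delta=DD^*/A^2$ has symbol between $A^{-C}|p|^2$ and $1$. With
$f=A^{-2}\Delta^{-1}(1-q(\Delta))D\phi$ we have
\[
D(\phi-D^*f)=q(\Delta)D\phi,\qquad
\|q(\Delta)D\phi\|^2\leq A^Cl^{d+1}n^{-d-3},
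\]
by Plancherel's theorem and $|\hat\phi|\leq\|\phi\|_1$.

This divergence has sum zero and lives in a cube of side $l+CnA$. By the
Poincar\'e inequality in that cube and the existence of $J$, it equals
$D\phi'$ with $\|\phi'\|\leq A^C(l/n)^{(d+1)/2}$, provided $n\geq l$. Take
$n=A^{C'}l$. Then
\[
\phi=\psi+D^*f+\phi',\qquad\psi\in\cE,\qquad\|\phi'\|\leq1/10,
\]
with all terms supported in $B''=A^{C''}B'$. Since $\psi\perp D^*f$, we have
$\|\psi\|\leq1.1$. Therefore every $m\in\cE$ satisfies
\begin{equation}\label{local}
\|m\|_{B'}\leq1.1\,\|\Pi_{B''}m\|+0.1\,\|m\|_{B''}.
\end{equation}

Now run the Langevin dynamics on $\xi+\cE_B$ and on $\xi'+\cE_B$ with the same
noise. The difference $m_t\in\cE$ solves $\dot m=-\Pi_B\mathcal H_tm$, where
$\mathcal H_t$ is an average of Hessians of $\cS$. Hence
$\|m_t\|_{2B}\leq3\|\xi-\xi'\|_{2B}$. For $B''\subset B$,
\[
\frac d{dt}\Pi_{B''}m=-\Pi_{B''}m-\Pi_{B''}(\mathcal H_t-1)m .
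\]
Together with \eqref{local} this gives
$\limsup_t\|m_t\|_{B'}\leq\frac12\limsup_t\|m_t\|_{2B''}$. Iterate, and let
$t\to\infty$.
\end{proof}

We shall use the following {\it counting rule}. Consider objects with
connected skeletons and weights $w$ such that
$\sup_x\int_{T\ni x}we^{|T|/r}\leq\eta\leq r^{-C}$. Call two objects
neighbors if their skeletons are within $2r$. A connected collection has a
skeleton of cardinality at most $\sum(|T_i|+2r)$, obtained by adding
connecting paths. The total of $\prod(Cw_i)$, over connected collections of
at least two objects whose skeleton contains a given site, is at most
$r^C\eta^2$. This is the usual sum over spanning trees: a vertex with $j$
children gives a factor $(Cr^4|T|\eta)^j/j!$, and
$|T|^j/j!\leq r^je^{|T|/r}$.

\begin{lem}\label{remove}
There are absolute constants $Q$ and $C$ with the following property. Let
$\ln r\geq C(\ln A)^2$. Let $\cS_0$ be a quadratic action at scale $r$ with
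$\|\cS_0''-1\|\leq1/20$, and let the defects have size at most $r^{-Q}$, with
$\kappa_1=4$ and $\kappa_2=1/A$. Then there are real covariant functions
$V_Y(\xi,u)$, depending on cubes $Y$, such that
\begin{equation}\label{Vbound}
\sup_x\sum_{Y\ni x}|Y|^{10}\|V_Y\|_{C^3}\leq1/r
\end{equation}
and, with $\cS=\cS_0-\sum_YV_Y$,
\begin{equation}\label{equal}
\int\Xi\,e^{-\cS_0}=\big(1+O(L^{-50})\big)\int_{\cE'}e^{-\cS}.
\end{equation}
\end{lem}

\begin{proof}
We pass from an action $\cS$ and defects of size $\eta=r^{-Q}$ at scale $r$
to the same situation at scale $r'=r^{5/4}$, without changing
$\int\Xi e^{-\cS}$. In this step $\kappa_1$ decreases by $1/r$ and $\kappa_2$
is multiplied by $1-2/\ln r$. Thus $\kappa_1\geq3$ and $\kappa_2\geq1/(2A)$
at all scales. The exponents $C$ below do not depend on $Q$.

\step{Grouping.}
Enlarge each support to its $r'/2$-neighborhood. In each term of $\Xi$, merge
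the defects whose enlarged supports are connected by overlaps. By the
counting rule at scale $r'$, the merged defects with at least two members
have size at most $r^C\eta^2$.

Single defects with $|T|>r^{1.1}$ gain a factor $\exp(-r^{0.1}/2)$ from the
change of scale. Those with $\|b\|_1>A(\ln r)^3$ gain $\exp(-(\ln r)^2/2)$
from half of the decrease of $\kappa_2$. We call the other single defects
{\it small}.

\step{Averaging.}
The original support of a small defect lies in a cube $B_1$ of side
$3r^{1.1}$. Let $B$ be the concentric cube of side $r'/1000$. No other defect
in the same term of $\Xi$ comes near $100B$. By (M2) we may replace $K$ first
by its average $\widetilde K$ over $\theta|_{B_1}$, which is a function of
$\xi|_{100B_1}$ and still obeys \eqref{major}. We may then replace it by
$\bar K=E_B\widetilde K$. The $u$-dependence of the weight in $E_B$ costs
only a factor $r^C$ in norm. Put $\bar G=E_BG$ and $l=\Lip F$. We claim that,
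on $\cE$,
\begin{equation}\label{smooth}
\|\nabla^j\bar K\|\leq r^Ce^{\bar G+2.5l^2}\quad(0\leq j\leq3),\qquad
|\nabla^j\bar G|\leq r^C(1+l)\quad(1\leq j\leq3).
\end{equation}

To differentiate in a direction $\zeta\in\cE$, subtract from $\zeta$ an
element of $\cE_B$ that agrees with $\zeta$ on $100B_1$ and has norm at most
$r^C\|\zeta\|_{2B}$. Such an element is obtained by cutting $\zeta$ off
outside $101B_1$ and using $J$ to remove the resulting divergence along paths
in the surrounding shell. The subtraction does not change the derivative,
which now acts only on $e^{-\cS}$. It produces factors bounded by $r^C$ and
powers of centered $r^C$-Lipschitz functions $f$. We bound $|f(\xi)|$ by
$r^{C'}\cosh(r^{-C''}f(\xi-b))$ and include the exponentials in $F$. Lemma
\ref{cond}(i) then gives the first bound in \eqref{smooth}, and
\eqref{herbst} gives the second.

Both $\bar K$ and $\bar G$ depend only on $\xi|_{2B}$. We extend them to all
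fields by composing with the orthogonal projection onto $\cE|_{2B}$.

Let $\chi$ be a smooth decreasing function, equal to $1$ on $(-\infty,0]$ and
to $0$ on $[1,\infty)$. Split
\[
\bar K=V_\gamma+K',\qquad
V_\gamma=\chi\big(\bar G-\langle G\rangle+\tfrac13\ln\eta\big)\bar K .
\]
By \eqref{smooth}, $\|V_\gamma\|_{C^3}\leq r^C\eta^{-1/3}w_\gamma$, and
\[
\|K'\|\leq r^C\eta^{1/3}\exp\big(2\bar G-\langle G\rangle+2.5l^2\big).
\]
The last bound has the form \eqref{major} with $b=0$. By Lemma
\ref{cond}(ii) and the assumption on $r$,
\[
\Lip\bar G\leq Cr^{-c/\ln A}\big(l+2A(\ln r)^3\big)\leq(l+1)/100 .
\]
Since $\langle\bar G\rangle=\langle G\rangle$, the weight of $K'$ is at most
$r^C\eta^{1/3}w_\gamma$. So the defects $K'$ have size at most
$r^C\eta^{4/3}$. The $V_\gamma$, which are bounded by constants, have size at
most $r^C\eta^{2/3}$.

\step{Extraction.}
Put $\cS'=\cS-\int V_\gamma\,d\gamma$, so that
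$\Xi e^{-\cS}=\Xi\exp(-\int V_\gamma\,d\gamma)\,e^{-\cS'}$. Expand the
exponential as a gas of objects $-V_\gamma$ without exclusion, and merge all
objects whose supports overlap. An isolated $V_\gamma$ cancels against an
isolated $-V_\gamma$. By the counting rule, what remains has size at most
$r^C\eta^{4/3}$. In each merged object the nonconstant bounds \eqref{major}
still have disjoint supports, so the weights are submultiplicative.

It remains to replace $\cS$ by $\cS'$ in \eqref{major} and in $w$. The
components of $\nabla(\cS-\cS')$ are at most $\eta'=r^C\eta^{2/3}$. Hence the
right side of \eqref{major} changes by at most $\exp(\eta'\|b\|_1)$, and $G$
by at most $\eta'\|b\|_1$. Running the two Langevin dynamics on $\cE$ with the
same noise gives a covariant coupling of the two measures, with mean square
difference at most $A^C\eta'^2$ at each site. So $\langle G\rangle$ changes by
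at most $r^C\eta'((\Lip F)^2+|T|+\|b\|_1)$.

All these changes are absorbed by the decrease of $\kappa_1$ and $\kappa_2$
and by the room between $e^{|T|/r}$ and $e^{|T|/r'}$. For large $Q$ the new
size is at most $r^C\eta^{4/3}\leq r'^{-Q}$. The sum of the $V_\gamma$ over
all scales obeys \eqref{Vbound}, so every $\cS$ is indeed an action.

\step{The last scale.}
We stop at the last scale below $L/10$. For $\xi\in\cE$ let $\vartheta(\xi)$
be the vector in the unit cell of the lattice in (M1) for which
$\xi+\vartheta\in\cE'$. Up to a constant factor,
$\int_{\cE'}f=\int_\cE f(\xi+\vartheta(\xi))$. The corners $\vartheta_j$ of
the cell tend to zero, and $\langle\vartheta_j\cdot\nabla\cS\rangle=0$. By
\eqref{herbst},
\begin{equation}\label{round}
\exp\big(\cS(\xi)-\cS(\xi+\vartheta(\xi))\big)\to1
\quad\text{in mean square for }\langle\cdot\rangle .
\end{equation}
Convexity also gives
$e^{-\cS(\zeta+\vartheta)}\leq2\sum_je^{-\cS(\zeta+\vartheta_j)}$ for every
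field $\zeta$. By Lemma \ref{cond}(i), a family of defects therefore
contributes at most $L^C\prod w_\gamma$, relative to $\int_{\cE'}e^{-\cS}$.
The sum over nonempty families is at most $L^{C-4Q/5}$.
\end{proof}

The transformations in this proof are identities on each coset separately, and
a linear function of norm one can be added to $F$ in the last step. Thus the
first two moments of a normalized linear function of the coset also agree on
the two sides of \eqref{equal}, up to $O(L^{-50})$.

\begin{lem}\label{homog}
In the situation of Lemma \ref{remove}, the function
\[
\frac1{|\Lambda|}\sum_{x,x'}e^{ip\cdot(x-x')}\,
\partial_{u_x}\partial_{u_{x'}}\ln\int\Xi\,e^{-\cS_0}\,\Big|_{u=0}
\]
is bounded uniformly in $p$ and $L$, and has the form \eqref{form}.
\end{lem}

\begin{proof}
We use \eqref{equal}. The term with two derivatives on one $V_Y$ is bounded
and Lipschitz in $p$, by \eqref{Vbound}. The other term is
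$|\Lambda|^{-1}\Var F_p$, where
$F_p=\sum_xe^{ip\cdot x}\partial_{u_x}\sum_YV_Y$. As
$\Lip F_p\leq C|\Lambda|^{1/2}$, \eqref{round} lets us compute this variance
with $\langle\cdot\rangle$, and it is bounded.

Let $\cL\geq0$ be the operator of the Langevin dynamics on $\cE$, and let
$\Pi$ be the projection onto $\cE$. The Helffer--Sj\"ostrand formula
\cite{HS} reads
\begin{equation}\label{HS}
\Var F_p=\Big\langle\overline{\nabla F_p}\cdot\sum_{j\geq0}
\big[-(\cL+1)^{-1}\Pi(\cS''-1)\big]^j(\cL+1)^{-1}\Pi\,\nabla F_p\Big\rangle .
\end{equation}
The series converges geometrically. The symbol $\hat\Pi(p)$ is the identity at
$p=0$. For $p\neq0$ it projects onto the orthogonal complement of a vector
$\hat D(p)^*=iEp+O(p^2)$, where $E$ is a real matrix with $|Ep|\geq c|p|/A$.

Give covariant fields $\phi(\xi)\in\mathbb C^{\Lambda\times I}$ the norm
$(|\Lambda|^{-1}\langle\|\phi\|^2\rangle)^{1/2}$, with inner product
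$(\cdot,\cdot)$. Call a sequence of them, indexed by $L$, {\it regular} if
their supremum norms and their $\ell^2$ Lipschitz constants are bounded. The
field $\nabla F_0$ is regular. Regularity is preserved by $\cS''$, because of
\eqref{Vbound}, and by $(\cL+1)^{-1}$, because the Langevin flow is a
contraction.

By the Poincar\'e inequality, each normalized Fourier coefficient of a regular
field has bounded variance. The modes in a small ball therefore carry little
of the norm of $\phi-\langle\phi\rangle$, uniformly in $L$. The mean
$\langle\phi\rangle$ is periodic, and $\hat\Pi$ is Lipschitz outside the ball.
Define the orthogonal projection
\[
\Pi_p\phi=\Pi^\perp\phi+\hat\Pi(p)\bar\phi ,
\]
where $\Pi^\perp$ is $\Pi$ with the zero mode removed, and the constant field
$\bar\phi$ is the spatial mean of $\langle\phi\rangle$. It follows that
\[
\Pi(e^{ip\cdot x}\phi)=e^{ip\cdot x}\Pi_p\phi+o(1)
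\qquad(p\to0,\ L\to\infty).
\]
Approximating $\hat\Pi$ by trigonometric polynomials, we also see that
$\Pi_p\phi$ is a uniform limit of regular sequences. Both facts extend to
such limits.

Finally, $\cS''$ commutes with $e^{ip\cdot x}$ up to $O(|p|)$, and
$\nabla F_p=e^{ip\cdot x}\nabla F_0+O(|p|)$. Going through \eqref{HS} term by
term, we get
\[
|\Lambda|^{-1}\Var F_p=
\big(\nabla F_0,[\Pi_p(\cL+\cS'')\Pi_p]^{-1}\Pi_p\nabla F_0\big)+o(1),
\]
also for $p=0$. Let $\mathcal G=[\Pi_0(\cL+\cS'')\Pi_0]^{-1}\Pi_0$. For
$p\neq0$, the range of $\Pi_p$ is the orthogonal complement, in the range of
$\Pi_0$, of the constant field $\psi=\hat D(p)^*$. Hence the last expression
equals
\[
(\nabla F_0,\mathcal G\nabla F_0)
-\frac{|(\psi,\mathcal G\nabla F_0)|^2}{(\psi,\mathcal G\psi)}+o(1).
\]
Here $\mathcal G$ is real, and $(\psi,\mathcal G\psi)$ lies between
$|\psi|^2/1.1$ and $|\psi|^2/0.9$. This is \eqref{form}.
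\end{proof}

\section{The World Lines as a Divergence Free Field}

We now bring the partition function of the gas into the form required in
Lemma \ref{remove}.

\step{The parameters.}
When the unit of time is made large, $a$ and $R_0$ become small with a fixed
ratio, and the chemical potential takes a new value $g$. In the new units put
$\delta_0=a$ for $d=3$ and $\delta_0=1/|\ln a|$ for $d=2$, and let
$\ell=|\ln\delta_0|$. For small $\mu$ we can choose the unit, the mesh and an
integer $r_0$ so that, up to factors of two,
\[
g\sim\ell^{-q},\qquad h\sim1/\ell,\qquad r_0\sim g^{-3}.
\]
Changing the unit and $h$ by factors that tend to $1$, we make $\beta$ and
$L/h$ multiples of $r_0$. We divide $\Lambda$ into {\it blocks} of $r_0$
sites on a side.

The exponent $q$ is a large constant, and $\ell\to\infty$ as $\mu\to0$.
Constants $C$ and $c$ do not depend on $q$. Thus $\ell^Cg^c$,
$g^{-C}\delta_0^c$ and $\delta_0^{-C}e^{-c\ell^2}$ are all as small as we
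please. In this section $o(1)$ refers to $\mu\to0$.

The coupling constant is
\begin{equation}\label{delta}
\delta=\int\Big(1-\mathbb E\exp\Big(-\int_0^1v(|y+X_t|)\,dt\Big)\Big)dy,
\end{equation}
where $X$ is the difference of two independent Brownian motions with
generator $\Delta$. By Appendix A, $c\delta_0\leq\delta\leq C\delta_0$. We put
\[
n_0=gh^d/\delta,\qquad n_*=\lfloor g^{-1/10}n_0\rfloor .
\]
The typical number of particles in a cell will be close to $n_0$.

\step{The flow.}
Let $p_t$ be the heat kernel. For a site $x$ with spatial position $y_x$ put
\[
\varphi_x(y)=(1-e^{-c_1\ell^2})h^{d/2}p_{1/2}(y-y_x)\quad
\text{if }|y-y_x|_\infty\leq h(\lfloor\ell/h\rfloor+\tfrac14),
\]
and $\varphi_x(y)=0$ otherwise. A piece from $y$ to $y'$ is a straight line
plus a Brownian bridge. Let $\mathbb B$ be the law of the bridge, and
$\mathbb B'$ this law conditioned on the bridge staying within $\ell$ of the
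origin. Poisson summation gives
\[
h^d\sum_{y''\in h\Z^d}p_{1/2}(y-y'')p_{1/2}(y''-y')
=p_1(y-y')\big(1+O(e^{-c\ell^2})\big).
\]
Hence, for small $c_1$,
\begin{equation}\label{split}
p_1(y-y')\,\mathbb B=\sum_x\varphi_x(y)\varphi_x(y')\,\mathbb B'
+\text{remainder},
\end{equation}
where $x$ runs over one slab. The remainder is a positive measure, of mass at
most $e^{-c\ell^2}$ for each $y$. This is a splitting of the kind used for
Markov chains \cite{Num}. A piece taken from the term $x$ is said to pass
through the {\it hub} $x$.

Two successive hub pieces of a world line are connected by a {\it link}. An
{\it ordinary} link is just their common endpoint. Its {\it type} $z$ is the
spatial displacement between the hubs, its weight is
$K_z=\int\varphi_x\varphi_{x+(z,1)}$, and its point has density
$\varphi_x\varphi_{x+(z,1)}/K_z$. There are $\ell^C$ types, and
$\sum_zK_z=1+O(e^{-c\ell^2})$.

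An {\it exceptional} link $\sigma$ is a maximal run of remainder pieces. Its
measure, including the two factors $\varphi$ and the chemical potential, is
$\nu$. A closed world line made only of remainder pieces is regarded as an
exceptional link without ends. Such loops give a separate Poisson factor and
obey the same bounds, so we shall not mention them separately.

The {\it territory} of $\sigma$ is the connected set of sites that are within
$10\ell$ in space and $2$ in time of one of its points. Let $\cp_x(\sigma)$ be
the largest probability that a piece through $x$, between two ordinary links
of given types, comes within $R_0$ of $\sigma$. Let $|\sigma|$ be the sum of
the duration of $\sigma$, the number of its successive unit displacements, and
$\delta^{-1}\sum_x\cp_x(\sigma)$. By Appendix A,
\begin{equation}\label{excep}
\int_{\sigma\text{ leaves }x}\exp(\ell^{-C}|\sigma|)\,d\nu\leq e^{-c\ell^2}.
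\end{equation}

Suppose that $n_{x,z}$ ordinary links of type $z$ and $m_x$ exceptional links
leave $x$, and put $n_x=m_x+\sum_zn_{x,z}$. The same number of links must
arrive at $x$. Symmetrizing the particles at every integer time, we obtain
\begin{equation}\label{flow}
Z=\sum\int\prod_x\Big[n_x!\prod_z\frac{(e^gK_z)^{n_{x,z}}}{n_{x,z}!}\,
\frac{\nu^{\otimes m_x}}{m_x!}\Big]\,\cW .
\end{equation}
The factor $n_x!$ counts the bijections between incoming and outgoing links,
as in the theory of loop ensembles \cite{LJ}. The factor $\cW$ is the average
of the Boltzmann factor over independent uniform bijections, link points and
bridges.

We include in this average a source factor $\prod_xs_x$, with
$s_x=1+u_xO_x+\frac12u_x^2O_x^2$. For the tilted measure in Lemma
\ref{key}(a) we take $s_x=e^{(u+u_x)O_x}$ instead.

\step{The interaction.}
A hub is {\it dense} if $n_x>n_*$, and {\it obstructed} if
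$\sum_\sigma\cp_x(\sigma)>g$. Let $\mathcal Z$ be a set of sites. The
{\it core} consists of the sites that are, in their own slab, within distance
$10\ell$ of a dense or obstructed hub or within $R+10\ell$ of $\mathcal Z$.
Let $U_0$ be the union of the blocks that meet the core or a territory,
together with the adjacent blocks. We write $n(U)=\sum_{x\in U}n_x$, and
{\it near} means within a fixed power of $\ell$.

\begin{lem}\label{inter}
One has
\[
\cW=e^{\sum_x\Phi_x}\sum_{\mathcal Z}\sum_{U\supset U_0}
\mathcal F(\mathcal Z,U),
\]
where $U$ runs over unions of blocks. The function $\mathcal F$ is a product
over the components of $U$, and each factor depends only on the links meeting
its component. A component $U$ with $j$ blocks outside $U_0$ and $m$
exceptional links satisfies
\begin{equation}\label{Fbound}
|\mathcal F|\leq\delta^j\exp\big(g^{3/2}n(\mathrm{core})+\delta^5n(U)+m\big)
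\prod_{x\in\mathcal Z}\sup|s_x-1| ,
\end{equation}
with the core and $\mathcal Z$ restricted to $U$. The function $\Phi_x$
depends on the counts within $r_0$ sites of $x$ and has these properties.

(a) If no dense hub is near $x$, then $\Phi_x=\hat\Phi_x+O(\delta^5)$, where
$\hat\Phi_x$ is a translation covariant function of the counts $n_{x',z}$ and
$n_{x'}$ near $x$. Moreover
\begin{equation}\label{first}
|\hat\Phi_x-\Phi_x^{(1)}|\leq g^{1/2}\delta n_0^2,\qquad
\Phi_x^{(1)}=-\frac12\sum w\,\frac{n_1n_2}{n_x}\,\frac{n_3n_4}{n_{x'}} .
\end{equation}
The sum is over the hubs $x'$ in the slab of $x$, and over an incoming and an
outgoing type at each of $x$ and $x'$, with counts $n_1,\dots,n_4$. The
coefficient $w\in[0,\ell^C\delta]$ is the mean of $1-e^{-\int v}$ for two
independent pieces of these kinds.

The function $\hat\Phi_x$ and the bound \eqref{first} extend analytically to
complex counts for which each $|n_{x'}|\geq n_0/4$ and the absolute values of
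the incoming counts, and of the outgoing counts, sum to at most $4n_0$ at each
hub.

(b) Let $m'_x$ be the number of ends of exceptional links at $x$. Always,
\[
\Phi_x\leq\ell^Cg^{9/5}n_x-1_{x\ \mathrm{dense}}\,
\big(\ell^{-C}g^{9/10}n_x-m_x'\big).
\]
\end{lem}

\noindent Appendix B contains the proof.

\step{Expansion about a constant flow.}
Consider the constant counts $n_x=\nb$, $n_{x,z}=\nb k_z$, where
$n_0/2\leq\nb\leq2n_0$, $\sum k_z=1$ and $|\ln(k_z/K_z)|\leq\sqrt g$. By
\eqref{delta} and \eqref{split},
\[
\Phi_x^{(1)}=-\tfrac12\delta'\nb^2,\qquad\delta'=\delta h^{-d}(1+o(1)).
\]
Let $\Phi'_z$ be the result of applying
$\partial/\partial n_{x,z}+\partial/\partial n_x$ to
$\sum_{x'}\hat\Phi_{x'}$. By Cauchy's estimates, $\Phi_z'=O(\ell^Cg)$ and
$\sum k_z\Phi_z'=-\delta'\nb(1+o(1))$. Therefore
\[
k_z\mapsto\frac{K_ze^{\Phi_z'}}{\sum_{z'}K_{z'}e^{\Phi'_{z'}}},\qquad
\nb\mapsto\nb+\frac{h^d}\delta\Big(g+\ln\sum_zK_ze^{\Phi_z'}\Big)
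\]
maps this convex set into itself. By Brouwer's theorem we can fix $\nb$ and
$k$ so that
\[
k_z=K_ze^{g+\Phi_z'},\qquad\nb=n_0(1+o(1)).
\]

Let $-R_x$ be $\Phi_x$ minus the first order Taylor polynomial of
$\hat\Phi_x$ at this point. Absorb a factor $1+o(1)$ in $\nu$. Up to a
constant, the weight in \eqref{flow} is then
\begin{equation}\label{weight}
\prod_x\pi_xe^{-R_x}\sum\mathcal F,\qquad
\pi_x=n_x!\prod_z\frac{k_z^{n_{x,z}}}{n_{x,z}!}\,
\frac{\nu^{\otimes m_x}}{m_x!}.
\end{equation}
Put $f_x=n_x-\nb$, $\psi(f)=\delta|f|\min(|f|,n_*)$, and
\[
\tau_x=\sum_z|n_{x,z}-k_zn_x|+\Big|n_x-\sum_zn_{x-(z,1),z}\Big| .
\]
Let $X$ be a set with no dense hub near it, and $X^+$ its
$r_0$-neighborhood. We claim that, with $\epsilon=g^c$,
\begin{equation}\label{coerc}
\sum_{x\in X}\big|R_x-\tfrac12\delta'f_x^2\big|\leq\delta^4|X|+
\sum_{x\in X^+}\big(\epsilon\psi(f_x)+g^{-1/4}\psi(\tau_x)\big).
\end{equation}

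To see this, let $a_1$ be the largest deviation of a count near $x$ from the
constant flow. Let $a_2$ be the largest deviation from $n_x/\nb$ times that
flow. Consider the convex cone on which each link count lies between zero and
the counts of its two hubs. There the gradient of $\Phi_x^{(1)}$ differs from
its value at the constant flow by at most $\ell^C\delta$ times the distance to
that flow. On multiples of the constant flow, the Taylor remainder of
$-\Phi_x^{(1)}$ is exactly $\frac12\delta'f_x^2$.

The Taylor remainder of $\hat\Phi_x-\Phi_x^{(1)}$ is at most
$\ell^Cg^{1/2}\delta a_1^2$. This follows from Cauchy's estimates if
$a_1\leq\ell^{-C}n_0$, and directly from \eqref{first} otherwise. Thus
\[
\big|R_x-\tfrac12\delta'f_x^2\big|\leq
\ell^C\delta\,(a_1a_2+g^{1/2}a_1^2)+\delta^4 .
\]

Now $f_x=\sum_zk_zf_{x-(z,1)}$, up to a sum of nearby $\tau$'s. Iterate this
$j$ times. After $j$ steps, the laws of the random walks with step
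distribution $k$ from two nearby sites differ by $\ell^Cj^{-1/2}$ in total
variation, because the steps $0$ and $\pm he_i$ have probability at least
$\ell^{-C}$. Since $\psi$ is comparable to a convex function vanishing at
zero,
\[
\sum_X\psi(a_2)\leq\ell^C\sum_{X^+}\big(j^{-1/2}\psi(f_x)+j^C\psi(\tau_x)\big).
\]
Use $\delta a_1a_2\leq C(j^{-1/4}\psi(a_1)+j^{1/4}\psi(a_2))$, and let $j$ be
a small power of $1/g$. This proves \eqref{coerc}.

If a dense hub is near $x$, Lemma \ref{inter}(b) gives instead
\begin{equation}\label{densebd}
R_x\geq1_{x\ \mathrm{dense}}\,\ell^{-C}\psi(f_x)-m_x'
-\epsilon\sum_{x'\text{ dense, near }x}\psi(f_{x'}).
\end{equation}

\step{The continuous field.}
Let $I=\{z:\nb k_z\geq\nb^{1/2}\}$, and call the other types {\it rare}. The
links of types $0,he_1,\dots,he_d$ belong to $I$ and form a skew cubic
lattice. Replace each rare or exceptional link by a {\it route} with the same
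ends. This is a path in the skew lattice, whose edges may be traversed in
either direction, and which follows the link. Its length is at most $\ell^C$
for a rare link and $\ell^C|\sigma|$ for an exceptional one.

The result is a divergence free integer flow $\tilde n$ on the links with
types in $I$. In \eqref{flow} we may sum independently over $\tilde n$, the
rare counts and the exceptional links, provided negative counts are given
weight zero.

Take as two-cells the squares of the skew lattice and, for every other link
with type in $I$, a cell bounded by that link and a route for it. Let
$\theta$ assign independent uniform numbers in $[0,1)$ to the cells, and put
\[
\eta=\tilde n+\partial\theta-(\text{the value of $\tilde n$ for the
constant counts}),\qquad\xi_x=M^{1/2}\eta_x ,
\]
where
\begin{equation}\label{M}
\eta_x\cdot M\eta_x=\sum_{z\in I}\frac{\eta_{x,z}^2}{\nb k_z}
+\Big(\delta'-\frac1\nb\Big)\Big(\sum_{z\in I}\eta_{x,z}\Big)^2 .
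\end{equation}
This form lies between $g/2$ and $1$ times its first term. Hence
$D=\nb^{-1/2}\operatorname{div}M^{-1/2}$ meets the requirements of Section 3
with $A=g^{-C}$.

Property (M1) holds because $\eta$ is uniformly distributed on the divergence
free fields whose $d+1$ winding numbers lie in a shifted integer lattice. A
constant field of unit winding has norm $O(L^{(1-d)/2})$.

For (M2), note that given $\eta$, the field $\theta$ is uniform among the
solutions of an equation that prescribes $\partial\theta$ modulo $1$. If two
fields solve it in $50B$, their difference agrees on $B$ with a cycle modulo
$1$ supported in $100B$. The reason is that a cube of dimension at least three
has trivial second homology relative to its boundary. (This fails for $d=1$.)
The required invariance holds because a divergence free field supported in $B$
is the boundary of a real two-chain in $100B$, which can be added to $\theta$.

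Next we define the quadratic action. Let $E_x(\xi)$ be the quadratic Taylor
term of $-\hat\Phi_x-\frac12\delta'f_x^2$, evaluated with deviations
$\eta_{x',z}$ for $z\in I$, no deviations for rare types, and
$f_{x'}=\sum_z\eta_{x',z}$. The proof of \eqref{coerc} applies to these real
data. Since $\delta\nb\leq g$, it gives
\[
\sum_X|E_x(\xi)|\leq C\epsilon\|\xi\|_{X^+}^2+\|D\xi\|_{X^+}^2 .
\]
The contraction $\mathcal T=(1-D^*D/\|D\|^2)^{r_0}$ is the identity on $\cE$,
and $\|D\mathcal T\|^2\leq\|D\|^2/r_0\leq\epsilon$. Put
\[
\cS_0=\sum_x\cS_x,\qquad\cS_x(\xi)=\tfrac12|\xi_x|^2+E_x(\mathcal T\xi).
\]
Let $r_1=g^{-C}$ exceed the ranges of $\cS_x$ and $R_x$, and from now on let
$X^+$ denote the $r_1$-neighborhood. For all fields $\xi$,
\begin{equation}\label{S0}
\sum_{x\in X}\big|\cS_x(\xi)-\tfrac12|\xi_x|^2\big|
\leq C\epsilon\|\xi\|_{X^+}^2 .
\end{equation}

\step{Good and bad sites.}
Put
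\[
\Delta_x=\sum_z\frac{|n_{x,z}-\nb k_z|}{(1+\nb k_z)^{1/2}},\qquad
\lambda_x=\sum_{\sigma:\ x\text{ in its territory}}
\big(1+\delta^{-1}\cp_x(\sigma)\big).
\]
Note that $\sum_x\lambda_x\leq\ell^C\sum_\sigma|\sigma|$. A site is {\it good}
if $\Delta_x\leq\Theta$ and $\lambda_x\leq\Theta$. Here $\Theta$ is a power of
$1/g$, much larger than all the others that occur. Dense and obstructed hubs
are bad.

Let $Y$ be the set of bad sites. Let $b$ be the contribution to $\xi$ of the
routes of all exceptional links and of the deviations $n_{x,z}-\nb k_z$ with
$x\in Y$. Put $\zeta=\xi-b$. Up to errors $g^{-C}\nb^{-1/4}$, which come from
$\theta$ and from rare links, $\zeta_x$ vanishes on $Y$ and equals
$M^{1/2}(n_{x,z}-\nb k_z)_{z\in I}$ elsewhere.

Write $\pi_x$ as $n_x!\,\nb^{-n_x}$ times a product of unnormalized Poisson
weights. At a good site, Stirling's formula gives
\begin{equation}\label{stir}
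\pi_xe^{-\delta'f_x^2/2}=c_*\,\pi_x^0\,
\exp\big(-\tfrac12|\zeta_x|^2+O(\nb^{-1/5})\big),\qquad|\ln c_*|\leq\ell^C .
\end{equation}
Here $c_*$ is a constant, and $\pi_x^0$ is the product of
$(\nb\nu)^{\otimes m_x}/m_x!$ and the Poisson probabilities, with means
$\nb k_z$, of the rare counts.

If $x\notin Y^+$, then $D\zeta=O(\Theta\nb^{-1/2})$ in the range of $\cS_x$,
so $\mathcal T\zeta$ is close to $\zeta$ there. Taylor's formula for
$\hat\Phi_x$ then gives
\begin{equation}\label{goodsite}
\pi_xe^{-R_x}=c_*\,\pi_x^0\,e^{-\cS_x(\zeta)}\big(1+O(\nb^{-1/5})\big).
\end{equation}

Divide \eqref{weight} by
$c_*^{|\Lambda|}e^{-\cS_0(\zeta)}\prod_{x\notin Y}\pi_x^0$. What remains of
the factors with $x\in Y^+$ is at most
\begin{equation}\label{badsite}
\exp\Big(C\epsilon\|\zeta\|^2_{Y^{++}}+\sum_{Y^+}m'_x\Big)
\prod_{x\in Y}\pi_x\exp\big(\ell^C-\ell^{-C}\psi(f_x)+g^{-1/4}\psi(\tau_x)\big).
\end{equation}
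This follows from \eqref{coerc}, \eqref{densebd}, \eqref{S0} and
\eqref{stir}, with two observations. At good sites,
$\epsilon\psi(f_x)+g^{-1/4}\psi(\tau_x)\leq
C\epsilon|\zeta_x|^2+O(\nb^{-1/5})$. The terms $\frac12\delta'f_x^2$ are
missing at the $\ell^C$ sites near a dense hub, but there $\psi(f_x)$ is at
most $g^{-C}$ if $x$ is good, and at most $\delta n_*^2$ if $x$ is not dense.
The gain in \eqref{densebd} therefore pays for what is needed. The bound
\eqref{badsite} holds separately for each component of $Y^{++}$.

Let $\tau_x'$ be the first term of $\tau_x$. The second term is at most
$m_x'$, and $g^{-1/4}\psi(m'_x)\leq m'_x$. Summing over all the data of the
links that leave a site, we have
\begin{equation}\label{moment}
\sum\int\pi_x\exp\Big(-\ell^{-C}\psi(f_x)+4g^{-1/4}\psi(\tau_x')+\Delta_x
+\sum_\sigma\big(\ell^{-C}|\sigma|+c\ell^2\big)\Big)\leq e^{g^{-C}} .
\end{equation}
Indeed, fix $n_x=n$. By \eqref{excep}, the sum is $\exp(O(ne^{-c\ell^2}))$
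times a multinomial expectation, in which the exceptional outcome has
probability at most $e^{-c\ell^2}$. Multinomial counts are sub-Gaussian with
variance $n$. Use $\psi(\tau)\leq\delta\tau^2$ if $n\leq n_*$, and
$\psi(\tau)\leq\delta n_*\tau$ otherwise. Then the mean of
$\exp(8g^{-1/4}\psi(\tau_x'))$ is at most
$\exp(\ell^C+g^{1/3}\psi(f_x))$. The binomial generating function bounds the
mean of $e^{2\Delta_x}$ by $\exp(\ell^C(1+|f_x|\nb^{-1/2}))$. The Schwarz
inequality and a sum over $n$ give \eqref{moment}.

\step{The defects.}
We sum over the exceptional links, over the set $Y$, which must contain every
site with $\lambda_x>\Theta$, and over the outgoing counts at the sites of
$Y$. These data determine $b$. We must require that the other sites be good
and that the prescribed counts agree with $\tilde n$. We attach the
indicators of these conditions to every factor that depends on the sites
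concerned; repeating an indicator changes nothing.

By \eqref{goodsite}, the factor at $x\notin Y^+$ is then the sum of $1$, a
term $O(\nb^{-1/5})$, and minus the indicator that some site within $r_1$ of
$x$ fails to be good. Expand the product of these factors. Each resulting term
is described by objects of five kinds:
\begin{itemize}
\item[1] a site with a factor $O(\nb^{-1/5})$;
\item[2] a site with a failure indicator;
\item[3] a block of $U\setminus U_0$;
\item[4] a site of $\mathcal Z$, with its part of the core;
\item[5] a site that is in $Y$ or has $m_x>0$, with its prescribed data and
the territories of its exceptional links.
\end{itemize}
Let $r=\nb^{1/(20Q)}$. Merge objects whose $r$-neighborhoods overlap, and
average over the independent Poisson counts of rare types outside $Y$. The
weight factorizes over the merged objects, and so does
$\exp(\cS_0(\xi)-\cS_0(\xi-b))$. Hence
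$Z=\text{const}\int\Xi e^{-\cS_0}$, and it remains to estimate the size.

A failure at $x$ implies that, at some site $x'\notin Y$ within $2r_1$,
either $|\zeta_{x'}|\geq g\Theta$ or the part $\Delta^{\rm rare}_{x'}$ of
$\Delta_{x'}$ due to rare types exceeds $\Theta/2$. Its indicator is therefore
at most
\[
\exp\Big(-2\sqrt\Theta+r_1^{-5}\sum_{x'}
\big(|\zeta_{x'}|^2+\Delta^{\rm rare}_{x'}\big)\Big).
\]
The Poisson mean of $\exp\Delta_{x'}^{\rm rare}$ is at most $\exp\ell^C$.

Together with \eqref{badsite}, this bounds the activity of a merged object by
a constant times
\[
\exp\big(\cS_0(\xi)-\cS_0(\xi-b)+\|\xi-b\|_{X_0}^2/100\big),
\]
where $X_0$ is the $2r_1$-neighborhood of its bad sites and failure sites.
Write $\exp(\|\zeta\|^2_{X_0}/100)$ as a Gaussian average of
$e^{\phi\cdot\zeta}$, and split the activity in the same proportions. This
gives defects satisfying \eqref{major}, with
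$F(\xi)=\phi\cdot\xi+\text{const}$. As $\cS_0$ is quadratic,
$\langle G\rangle$ equals this constant. The average of $e^{4\|\phi\|^2}$
costs $\exp g^{-C}$ for each bad site or failure site.

The other costs are paid from \eqref{moment}, as follows.
\begin{itemize}
\item In \eqref{Fbound}, the part of
$g^{3/2}n(\text{core})+\delta^5n(U)$ due to a dense hub and its surroundings
is much smaller than $\ell^{-C}\psi(f_x)$. The part due to an obstructed hub
is much smaller than $\ell^{-C}\lambda_x$, since $\lambda_x\geq g/\delta$
there. Apart from the sources, what is left is at most $\delta^3$ per block.
\item We have $\|b\|_1\leq\ell^C(\sum_Y\Delta_x+\sum|\sigma|)$, and a
territory has at most $\ell^C|\sigma|$ sites. This covers
$\kappa_2\|b\|_1$ and $|T|/r$.
\item Let $|u|,|u_x|\leq u_R$. Then
$|s_x-1|\leq C_Ru_R(1+m)^4\leq C_Ru_R^{1/2}\exp(4u_R^{1/8}m)$, with $m$ as in
the definition of a local observable. The sum of these $m$ is at most
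$n(\text{core})+\sum|\sigma|$ times a constant depending on $R$ and $\ell$.
We choose $u_R$ last. Then the objects of kind 4 have arbitrarily small
weight, and the dense hubs and exceptional links lose arbitrarily little.
After rescaling the $u_x$, Cauchy's estimates give the same for the norm of
the Taylor polynomial.
\end{itemize}
Half of $\Delta_x$ and half of $\ell^{-C}|\sigma|$ in \eqref{moment} are still
unused. Since a bad site has $\Delta_x>\Theta$ or $\lambda_x>\Theta$, they
yield a factor $\exp(-\ell^{-C}\Theta)$ for each bad site.

The total weight per site is thus $O(\nb^{-1/5})$ for kind 1, $e^{-\sqrt\Theta}$
for kind 2, $\delta^{1/2}$ for kind 3, and $e^{-c\ell^2}$ for kind 5. By the
counting rule the size is at most $r^C\nb^{-1/5}\leq r^{-Q}$. Moreover
$\ln r\geq c\ell$, while $\ln A=O(q\ln\ell)$. So Lemmas \ref{remove} and
\ref{homog} apply. The second derivatives of $\ln Z$ are the covariances of
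the $O_x$, and we obtain parts (a) and (b) of Lemma \ref{key}.

For part (c), note that
\[
\cN=\nb(L/h)^d+\beta^{-1}\sum_{x,z}\eta_{x,z}
\]
is a function of the coset. By \eqref{round} and the remark after Lemma
\ref{remove}, we may compute its mean and variance with the weight
$e^{-\cS}$ on $\cE$, where $\cS''=1+o(1)$. Constant fields lie in $\cE$.
Hence \eqref{HS} and \eqref{M} give
\[
\Var\sum_{x,z}\eta_{x,z}=(1+o(1))|\Lambda|/\delta',
\qquad\text{that is,}\qquad P_L''=(1+o(1))/\delta .
\]
The mean of $\xi$ per site is $o(1)$, by \eqref{Vbound} and because
$\langle\nabla\cS\rangle$ is orthogonal to the constants. So
$\rho_L=(1+o(1))g/\delta$. This proves (c) and completes the proof of Lemma
\ref{key}, and with it the proof of the three theorems.

\appendix
\section{Appendix: Collisions of Brownian Paths}

Two paths {\it meet} if they are within $R_0$ of each other at some time. The
{\it sausage} of a path is the set of points within $R_0$ of its range. The
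moment method used below is classical; see \cite{LG}.

Let $\mathfrak h(y)$ be the probability that $X_t+tw$, with $|w|\leq\ell^C$,
comes within $2R_0$ of $y$ by time $1$. Once this has happened, the path
spends an expected time at least $cR_0^d/\delta_0$ within $4R_0$ of $y$ during
the next unit of time. The expected time spent there up to time $2$ has $L^1$
and $L^2$ norms in $y$ at most $CR_0^d$, because $\int_0^2t^{-d/4}dt<\infty$.
Therefore
\begin{equation}\label{hit}
\|\mathfrak h\|_1+\|\mathfrak h\|_2\leq C\delta_0 .
\end{equation}
By the strong Markov property, the probability that the sausage $S$ contains
$y_1,\dots,y_j$ is at most the sum over orderings of
$\prod_i\mathfrak h(y_i-y_{i-1})$, where $y_0=0$. Thus
\begin{equation}\label{kac}
\big\|\mathbb P(y_1,\dots,y_j\in S)\big\|_{L^s(\R^{dj})}\leq
j!\,(C\delta_0)^j,\qquad s=1,2.
\end{equation}

The same bound holds if $X$ is replaced by a bridge. Among $j+1$ equal open
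time intervals, one contains none of the first hitting times. The path before
that interval and the reversed path after it have a joint density at most
$(j+1)^{d/2}$ with respect to two independent Brownian motions. We apply
\eqref{kac} to each of them and sum over the divisions of the points.

We also use Finner's inequality \cite{Fin}. It states that
$\mathbb E\prod|f_i|\leq\prod\|f_i\|_{s_i}$ for functions of independent
variables, provided that for each variable the sum of $1/s_i$ over the
functions depending on it is at most $1$.

\begin{lem}\label{coll}
(i) $c\delta_0\leq\delta\leq C\delta_0$.

(ii) Consider a tree whose vertices are hub pieces in one slab, with distinct
links. Let the root have fixed endpoints and let all other links be ordinary.
The probability, given the endpoints, that all adjacent pieces meet has $L^2$
norm over the link points at most
$(\ell^C\delta)^{\#\mathrm{edges}}\prod\deg!$.

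(iii) For two independent pieces through the same hub, with the same ordinary
incoming type and the same ordinary outgoing type, the mean of
$1-e^{-\int v}$ is at least $\ell^{-C}\delta$.

(iv) The bound \eqref{excep} holds.
\end{lem}

\begin{proof}
(i) The upper bound follows from \eqref{hit}. For the lower bound we may
truncate $v$, in the original units, so that it is bounded. Let $\delta(t)$ be
\eqref{delta} with $t$ in place of $1$. It is increasing and subadditive, so
$2\delta\geq\int_0^\infty e^{-t}\delta(t)\,dt=\int f$, where
$(-2\Delta+v+1)f=v$. This equation gives
\[
\int f=\int\big(2|\nabla f|^2+v(1-f)^2+f^2\big).
\]
Dyson's lemma \cite{LY3,LY2} states that
$\int(2|\nabla\phi|^2+v\phi^2)\geq2\int U\phi^2$ on a ball centered at the
origin. Here $U\geq0$ is radial and vanishes for $r<R_0$, with
$\int Ur^2dr\leq a$ for $d=3$ and $\int U\ln(r/a)\,r\,dr\leq1$ for $d=2$. Take
$\phi=1-f$ and $U=c\delta_0$ on $1<r<2$. Since $(1-f)^2+f^2\geq1/2$, we get
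$\int f\geq c\delta_0$.

(ii) The square of the norm is the probability that the event occurs in two
replicas with the same endpoints and independent bridges. Each link point has
density at most $\ell^C$. Remove the conditioning on the bridges, fix the
displacements of the pieces, and integrate over their starting points, going
from the leaves to the root. Each edge gives $\ell^C|S\cap S'|$, where $S$ and
$S'$ are the sausages of the relative path in the two replicas.

By \eqref{kac} with $s=2$, the $L^j$ norm of $|S\cap S'|$ is at most
$(Cj\delta)^2$. Apply Finner's inequality, with $j$ the larger of the degrees
at the two ends of the edge. The product of these $j$ is at most
$\prod\deg^{\deg}\leq\prod e^{\deg}\deg!$.

(iii) A link point has density at least $\ell^{-C}$ on a cube of side $h/2$.
Up to an error $e^{-c\ell^2}$, the law of the relative path therefore dominates
$\ell^{-C}$ times Wiener measure with both ends in $[-h/4,h/4]^d$. We keep the
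potential only up to the time $t_0=h^2/\ell^2$. Paths that start in this cube
and are within distance $1$ of the origin at time $t_0$ contribute at least
$\delta(t_0)-e^{-c\ell^2}$, and $\delta(t_0)\geq t_0\delta/2$ by
subadditivity. They end in the cube with probability at least $\ell^{-C}$.

(iv) First let $\sigma$ be one piece with the Wiener law and a fixed start.
Integrating over starting points as in (ii), we bound $\sum_x\cp_x(\sigma)$ by
$\ell^C$ times an average of sausage volumes of $\sigma$ minus a bridge with
drift. On each half of the time interval, the bridge or its reversal has
bounded density with respect to Brownian motion. Jensen's inequality and
\eqref{kac} with $s=1$ therefore give a bounded exponential moment for
$\ell^{-C}\delta^{-1}\sum_x\cp_x(\sigma)$. The number of unit displacements
has all exponential moments.

By the Schwarz inequality, the remainder in \eqref{split}, weighted with
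$\exp(\ell^{-C}|\sigma|)$, still has mass at most $e^{-c\ell^2}$. Multiply
these bounds along the link and sum over its duration. For a closed loop,
which has at least $\beta$ pieces, bound the kernels of two pieces in
Hilbert--Schmidt norm and the others in operator norm.
\end{proof}

\section{Appendix: Proof of Lemma \ref{inter}}

The links are fixed throughout. A {\it join} is a pair consisting of an
incoming and an outgoing link at one hub. If the bijection contains it, it
carries a piece. A join is {\it pinned} if one of its links is exceptional.

Expand $\prod_xs_x=\sum_{\mathcal Z}\prod_{x\in\mathcal Z}(s_x-1)$, fix
$\mathcal Z$, and divide each factor $s_x-1$ by its supremum. The mutual
interaction of the exceptional links is a constant in $[0,1]$ that factorizes
over the components of $U_0$. We set it aside.

The Mayer series need not converge at high density. We therefore weaken the
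interaction by means of parameters $t$, expand for small $t$, and recover
$t=1$ from the fact that the dependence on each parameter is affine.

\step{The weakened interaction.}
For $U\supset U_0$ define $\cW(U;t)$ like $\cW$, using only the joins at hubs
in $U$ and the following rules.
\begin{itemize}
\item[1] Divide the incoming links of each dense hub into groups of between
$n_*/2$ and $n_*$, by a fixed rule depending on the counts. Keep the pair
factor of two joins if neither hub is dense, or if they are at the same hub
and in the same group.
\item[2] Keep the factor $o_p\in[0,1]$ for the interaction of a join $p$ with
the exceptional links, unless its hub is dense or obstructed.
\item[3] The remaining factors, including the sources, involve only joins in
the core. Multiply them to form one function $f_{\mathcal K}$ for each
component $\mathcal K$ of the core, so that $|f_{\mathcal K}|\leq1$. Replace
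it by $1+t_{\mathcal K}(f_{\mathcal K}-1)$. If $\mathcal K$ has no links, then
$f_{\mathcal K}$ is a constant and is set aside.
\item[4] Switch each exceptional link $\sigma$ on with weight $t_\sigma$ and
off with weight $1-t_\sigma$. If it is off, omit the factors in 1 and 2 for
the joins adjacent to it.
\end{itemize}
At $t=1$ this is the true interaction in $U$. We expand on the polydisc
\begin{equation}\label{disc}
|t_\sigma|\leq\delta^3,\qquad|t_{\mathcal K}|\leq g^{n(\mathcal K)} .
\end{equation}

\step{The polymers.}
Expand the pair factors into Mayer bonds, and expand the factors in 3. For a
join with no bond write $o_p=1+(o_p-1)$. Each term involves a set of joins,
which includes complete bijections at the hubs of every chosen $\mathcal K$.
At another hub, with $n$ links on each side, $j$ given disjoint joins are
present with probability
\[
n^{-j}\prod_{i=1}^j\Big(1-\frac{i-1}n\Big)^{-1}.
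\]
Expand the $i$th factor as a sum over finite sequences of indices smaller than
$i$, each index having weight $1/n$, and collect connected components. The
product becomes a sum over partitions of the $j$ joins, in which a class with
$i$ members has a weight $c_n(i)$.

This weight is a power series in $1/n$ with nonnegative coefficients, starting
at order $i-1$, and $c_i(i)\leq i^i/i!$. Hence, even for complex $n$ with
$|n|\geq i$,
\[
|c_n(i)|\leq e^i(i/|n|)^{i-1}.
\]
Up to $C^i$, this is a sum over trees on the class with weight $1/(4|n|)$ per
edge.

Call joins connected if they share a bond, a class, a link or a chosen
$\mathcal K$. Then $\cW(U;t)$ is the partition function of a gas of connected
sets $\gamma$ of joins, which may not share links. Let $\mathfrak z(\gamma)$
be their activities.

To bound them we use Penrose's inequality \cite{Pen}: for bonds with values in
$[-1,0]$, the sum over connected graphs is dominated by the sum over trees. If
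a tree has several pinned joins, cut edges until each part has only one, and
take that one as its root. The factors $t_\sigma$ restore a factor $\delta$
for each cut. A link point enters at most two trees or factors $o_p-1$, so by
Finner's inequality we may take the $L^2$ norm of each. For trees we use Lemma
\ref{coll}(ii). For an unpinned join the norm of $o_p-1$ is at most $\sqrt g$.

Since $\delta n_*\leq g^{9/10}$, we conclude that $|\mathfrak z(\gamma)|$ is
bounded by a sum over a forest of bonds and a forest of class edges, with the
following weights. Each join has a factor $Cg^{2/5}$, a factor $\deg!$ for its
bonds, and a factor $1/n_x$. At a hub of a chosen $\mathcal K$ the factors
$1/n_x$ are replaced by a single $1/n_x!$. Each bond has weight
$g^{1/20}/n_*$, and each class edge has weight $1/(4n_x)$.

Choose a spanning tree for all the connections. For a given $\gamma$, the
weights of the possible edges at one join sum to at most $1/2$. The edges
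outside the spanning tree can be specified by giving each join an ordered list
of children, so they contribute $C^{|\gamma|}$. The orderings absorb the
factorials.

In the spanning tree, the sum over the possible children of a join, with their
factors $1/n_x$, is bounded by a constant. Indeed, a hub has $n_x^2$ joins, of
which $n_x$ use a given link and at most $n_*n_x$ can be bonded to a given
join. The bijections of a chosen $\mathcal K$ have total probability one.
Summing over trees from the leaves, we get
\[
\sum_{\gamma\text{ using a given link}}|\mathfrak z(\gamma)|\,
g^{-|\gamma|/10}\leq g^{1/10}.
\]
This implies the Koteck\'y--Preiss condition \cite{KP}. Hence $\ln\cW(U;t)$
is a sum over clusters $\mathcal C$ in $U$, with weights $\phi(\mathcal C)$
that satisfy
\begin{equation}\label{KP}
\sum_{\mathcal C\text{ using a given link}}|\phi(\mathcal C)|\,
g^{-|\mathcal C|/20}\leq1 ,
\end{equation}
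where $|\mathcal C|$ is the number of joins, counted with multiplicity.

\step{The functions $\Phi_x$.}
Call a cluster {\it short} if $|\mathcal C|\leq\ell^{-C}r_0$, and {\it long}
otherwise. Take the short clusters for $t=0$ and $o_p=1$, and share the weight
of each equally among its joins. Let $\Phi_x$ be the amount received by the
hub $x$, and let $\Phi(U)$ be the sum of these clusters in $U$. Define
$\hat\Phi_x$ in the same way, using only the clusters with
$|\mathcal C|\leq\ell^2$. By \eqref{KP}, $\Phi_x-\hat\Phi_x=O(\delta^5)$ at
hubs that are not dense.

The expansion still converges if the weight of every tree bond is multiplied by
$\ell^{-C}g^{-9/10}$. So the clusters with at least two bonds contribute at
most $\ell^Cg^{9/5}n_x$. Those with one bond sum to the first order Mayer
term, in which every summand is nonpositive. If no dense hub is near $x$, this
term is $\Phi_x^{(1)}+O(\ell^C\delta n_*)$. The error comes from pairs of
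joins that share a link or a hub. This proves \eqref{first}.

At a dense hub, sort the unpinned joins present by their group and their two
types. There are at least $n_x-m_x'$ such joins and at most
$\ell^Cn_x/n_*$ sorts. By the Schwarz inequality, at least
$\ell^{-C}n_*(n_x-2m_x')-n_x$ pairs are of the same sort. Lemma
\ref{coll}(iii) now gives (b).

Summing a cluster over the labels of its links produces falling factorials of
the counts $n_{x',z}$, of degree at most $2\ell^2$. The counts $n_{x'}$ enter
through $1/n_{x'}$ and $c_{n_{x'}}$. This defines the analytic continuation.
It is dominated by the same sum with the link counts replaced by
$\lceil|n_{x',z}|+4\ell^2\rceil$ and the hub counts by $n_0/4$. The estimates
above apply to that sum with different constants. This proves (a).

\step{The function $\mathcal F$.}
Define
\[
\mathcal F(\mathcal Z,U;t)=\sum_{U_0\subset U'\subset U}
(-1)^{\#\text{ blocks in }U\setminus U'}\,\cW(U';t)\,e^{-\Phi(U')},
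\]
and let $\mathcal F(\mathcal Z,U)$ be its value at $t=1$, with the factors
that were set aside or divided out restored. M\"obius inversion gives the
representation in Lemma \ref{inter}. It factorizes because different
components of $U$ share neither links nor interactions. We estimate one
component in two ways.

First, all omitted factors have modulus at most one. So $|\cW(U';1)|$ is at
most the value for $t=0$ and $o_p=1$, which differs from $e^{\Phi(U')}$ only
through long clusters. By \eqref{KP},
\begin{equation}\label{sharp}
|\mathcal F|\leq2^j\exp\big(\delta^6n(U)\big).
\end{equation}

Second, on the polydisc \eqref{disc}, $\ln\cW(U';t)-\Phi(U')$ has three parts.
The first is the change $\Omega$ in the short clusters at $t=0$ caused by the
factors $o_p$. The second consists of the short clusters that contain a
parameter $t$, and is at most $2n(\text{core})+m$ in modulus. The third
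consists of the long clusters.

The first two parts lie in $U_0$ and so do not depend on $U'$. Since
$o_p\leq1$, comparing $\cW(U_0;0)$ with and without these factors gives
$\Omega\leq\delta^6n(U_0)$. Expand the exponential of the third part. Only
collections of long clusters that touch all $j$ blocks of $U\setminus U_0$
survive the alternating sum. Such a collection has at least $\ell^{-C}r_0j$
joins, because the core is separated from these blocks by a full block. By
\eqref{KP}, on the polydisc,
\[
|\mathcal F(\mathcal Z,U;t)|\leq\exp\big(-\ell^{-C}r_0j+2n(\text{core})+m
+2\delta^6n(U)\big).
\]

An affine function that is bounded by $1$ on a disc of radius $s\leq1$ about
the origin is bounded by $2/s$ at the point $1$. Applying this to each
parameter, we get
\begin{equation}\label{crude}
|\mathcal F|\leq\exp\big(-\ell^{-C}r_0j+C\ell\,(n(\text{core})+m)
+2\delta^6n(U)\big).
\end{equation}
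Finally, multiply the power $g^2$ of \eqref{crude} by the power $1-g^2$ of
\eqref{sharp}. Since $g^2r_0\sim1/g$, the result is \eqref{Fbound}.
\hfill$\Box$

\end{document}
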